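\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\lap}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Res}{Res}

\title{The conifold gap in Real Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

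\begin{document}
\maketitle

\begin{abstract}
We prove the conifold gap conjecture, in every genus, for the Real Gromov--Witten theory of the quintic threefold and of the bicubic. The Real potentials converge and continue analytically up to the conifold point. In the conifold frame each has at most one polar term, whose coefficient we compute.
\end{abstract}

\tableofcontents

\section{Introduction}

Real Gromov--Witten invariants are signed counts of holomorphic maps compatible with anti-holomorphic involutions. Georgieva and Zinger \cite{GZ1} defined them in every genus. For target curves they were computed by Georgieva and Ionel \cite{GI}, and Guidoni \cite{Gui} identified them, cover by cover, with his signed Real Hurwitz numbers. The building block of that theory is the Real sphere with one pair of branch points. It has a connected cover of weight $1/d$ in each odd degree $d$, and a doublet cover of weight $-1/2d$ in each degree $2d$. These two families make up the potential of a rigid Real rational curve in a Calabi--Yau threefold \cite{GI}:
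\begin{equation}\label{eqLocal}
\pm\sum_{d\text{ odd}}\frac1d\,\frac{e^{dt/2}}{2\sinh(d\hbar/2)}-\sum_{d\ge1}\frac1{2d}\,\frac{e^{dt}}{(2\sinh(d\hbar/2))^2}.
\end{equation}

For compact Calabi--Yau threefolds, the Real potentials are predicted by mirror symmetry. The predictions for disks, annuli and Klein bottles are treated in \cite{PSW,PZ}. In higher genus, Walcher's anomaly equation \cite{Wal} leaves finitely many constants undetermined at each step. The main constraint on them is the \emph{conifold gap}, found by Krefl and Walcher \cite{KW} in computations for local $\PP^2$. It says that at the conifold point of the mirror family, all the polar terms of a potential vanish except the leading one. Espreafico \cite{Esp} recently took the gap as a hypothesis in order to predict the Real invariants of the quintic up to genus $5$ and of the bicubic up to genus $9$.

The gap for the Complex invariants \cite{HKQ} is now a theorem. It was proved for local $\PP^2$ in \cite{Bri}, for toric threefolds in \cite{CCFZ}, and for the quintic by Chang, Guo, You and Zhang \cite{CGYZ}. In the Real theory the Complex invariants account for the doublets only. As far as we know, the Real gap has not been established for any compact target.

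\medskip
We prove it for the quintic and the bicubic. Let $\cG_\chi$ be the generating series of the Real maps whose domain, divided by its involution, is connected of Euler characteristic $-\chi$. Theorem \ref{thmMain} states that $\cG_\chi$ converges and continues up to the conifold point, and that in the conifold frame, with flat coordinate $t_c$,
\begin{equation}\label{eqIntro}
\cG^c_\chi=\frac{c_\chi}{t_c^{\chi}}+\text{holomorphic},\qquad
c_\chi=-(\chi-1)!\,[s^\chi]\,\frac1{4\sinh(s/2)\sinh(s)}
\end{equation}
for all $\chi\ge1$. In particular $\cG^c_\chi$ is holomorphic for odd $\chi$. These coefficients are the ones suggested by the comparison with gauge theory in \cite{KW2}. They are also the coefficients of the poles of (\ref{eqLocal}), see Remark \ref{remLocal}. Neither the statement nor the proof assumes the anomaly equation. We do not address the other hypotheses used in \cite{Esp}.

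\medskip
The proof realizes the threefold as a fixed component of a circle action on a smooth Real variety $Y$, whose other fixed points are a conjugate pair. The invariants of $Y$ are polynomials, so they have no singularity at the conifold. The key observation is that the derivative of $\cG^c_\chi$ in the direction which \emph{keeps the vanishing period constant} is a correlator of $Y$. It is therefore holomorphic, and the gap follows by homogeneity. The remaining pole cancels against the contribution of the conjugate pair, which we evaluate by topological recursion on the quotient of a cubic spectral curve by an involution.

Several ideas are borrowed from the Complex theory. Polynomiality of a master space comes from \cite{CGL}, and the transfer of the singularity to its extra fixed points from \cite{CGYZ}. Making an equivariant space smooth by promoting coefficients to variables is a device of Gu\'er\'e \cite{Gue}. The $x$--$y$ swap, which we use in the last step, is applied to the Complex gap in \cite{XY}.

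\medskip
Section \ref{secPrelim} fixes the conventions and recalls the results that we quote. Section \ref{secFrames} defines the conifold frame and states the theorem. In Section \ref{secMaster} we construct $Y$, derive its localization formula and deduce the analytic continuation. The gap is proved in Section \ref{secGap}, and the coefficient $c_\chi$ is computed in Section \ref{secLeading}.

\section{Preliminaries}\label{secPrelim}

\subsection{Real Gromov--Witten invariants}\label{subReal}

Let $Q=\{F_1=\dots=F_k=0\}\subset\PP^{k+3}$ be a smooth complete intersection with real coefficients, of multidegree $(a_j)=(5)$ or $(3,3)$. We write $a=\prod a_j$ for its degree and $H$ for the hyperplane class. The tangent bundle of $Q$ is stably the restriction of the virtual Real bundle
\begin{equation}
\Xi=\cO(1)^{\oplus(k+4)}-\cO-\textstyle\bigoplus_j\cO(a_j).
\end{equation}
The determinant of $\Xi$ is trivial. Its real part is stably four times the tautological bundle, hence spin. We fix a trivialization of the determinant and a spin structure. These data extend to projective spaces of larger dimension, and restrict to a real orientation of $Q$ as in \cite{GZ3}.

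For a Real map $f$ they give a stable trivialization of $f^*\Xi$, from which \cite{GZ1} constructs the canonical orientation of the moduli spaces. A \emph{doublet} is a Real curve with two connected components exchanged by the involution. For a Calabi--Yau threefold the orientations obey the following rules \cite{GZ2,GZ4}.
\begin{enumerate}[label=(\alph*)]
\item A disjoint union carries the product orientation.
\item Gluing two pairs of marked points into a pair of conjugate nodes has the sign $-1$, relative to the complex orientations of the smoothing parameter and of the diagonal.
\item Doublets of genus $h$ curves, with all positive marked points on one component, carry $(-1)^{h-1}$ times the complex orientation. Exchanging the two points of a pair reverses the orientation.
\end{enumerate}
We use the splitting, dilaton and divisor properties of the Real virtual classes \cite{GZ5}. We also use the virtual localization formula \cite{GP} for a circle action commuting with the involution, as in \cite{GZ3}.

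Let $N^{\mathbb R}_{g,d}$ be the invariant of connected Real curves of genus $g$ and degree $d$ in $Q$. Let $\mathcal F_h(t)$ be the Complex potential of genus $h$, including its degree $0$ terms.

\begin{definition}[Real potentials]
For $\chi\ge-2$,
\begin{equation}
\cG_\chi(t)=\sum_{d>0}N^{\mathbb R}_{\chi+1,d}\,e^{dt/2}+\frac{(-1)^{h-1}}2\,\mathcal F_h(t),
\end{equation}
where the last term is present only if $\chi=2h-2$. The homogeneous potentials are
\begin{equation}\label{eqHom}
G_\chi(X^0,X^1)=(X^0)^{-\chi}\cG_\chi(X^1/X^0)-\delta_{\chi,0}\,\tfrac{e(Q)}{48}\log X^0,
\end{equation}
where $e(Q)$ is the Euler characteristic.
\end{definition}

Constant maps from connected Real curves never contribute below, since $Q(\mathbb R)$ is a parallelizable threefold on which $H$ is torsion.

\subsection{Periods}\label{subPeriods}

Put $D=q\,d/dq$, $\mu=\prod a_j^{a_j}$ and $\delta=1-\mu q$. A \emph{period} is a solution, on the interval $I=(0,1/\mu)$, of
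\begin{equation}
\cD=D^4-\mu q\prod_{i=1}^4(D+\theta_i),\qquad(\theta_i)=(\tfrac15,\tfrac25,\tfrac35,\tfrac45)\text{ or }(\tfrac13,\tfrac13,\tfrac23,\tfrac23).
\end{equation}
A basis $\varpi_0,\dots,\varpi_3$ of the periods is given by
\begin{equation}\label{eqIQ}
I_Q=\sum_{d\ge0}q^{d+H/z}\,\frac{\prod_j\prod_{i=1}^{a_jd}(a_jH+iz)}{\prod_{i=1}^d(H+iz)^{k+4}}=\sum_{j=0}^3\varpi_j\,(H/z)^j \pmod{H^4}.
\end{equation}
We set $X=(\varpi_0,\varpi_1)$ and $t=\varpi_1/\varpi_0$. Both $\varpi_0$ and $Dt$ are positive on $I$. Indeed $\varpi_0=\sum A_dq^d$ and $\varpi_1=\sum A_d(\log q+h_d)q^d$ with $A_d>0$ and $h_d$ increasing, and the Wronskian is $\sum A_dA_e(1+\frac12(d-e)(h_d-h_e))q^{d+e}$.

By the mirror theorem \cite{Giv96}, the functions $P_i=\partial_iG_{-2}(X)$ are the periods $P_0=\frac a2\varpi_3$ and $P_1=-\frac a2\varpi_2$. Let $\cM$ be the dual of the space of periods, with the symplectic form $\omega=\sum dX^i\wedge dP_i$. Here and below, scalars are extended to functions of $q$. Evaluation at $q$ is an element $\Omega\in\cM$. The plane $\cE$ spanned by $\Omega$ and $D\Omega$ is Lagrangian. It is the graph of the Hessian $\tau$ of $G_{-2}$. The form $\omega$ is monodromy invariant, and the Yukawa coupling is
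\begin{equation}\label{eqYuk}
\omega(D\Omega,D^2\Omega)=(X^0)^2(Dt)^3\,\cG_{-2}'''=-\frac a{2\delta}.
\end{equation}

The \emph{conifold point} is $\delta=0$. The exponents of $\cD$ there are $0,1,1,2$, and the holomorphic periods form a space of dimension $3$. A fourth period is $X^1_c\log\delta+\text{holomorphic}$. Its coefficient $X^1_c$ is the \emph{vanishing period}, which we normalize by $X_c^1=\sqrt a\,\delta+O(\delta^2)$. The monodromy is a symplectic transvection, so $X^1_c$ is orthogonal to every holomorphic period.

From now on, \emph{holomorphic} means holomorphic at $\delta=0$. A series in $q^{1/2}$ and $\log q$ is \emph{analytic on $I$} if it converges for small $q>0$ and continues analytically along $I$.

\subsection{Graph sums}\label{subGraph}

A \emph{partition function} on a module $E$ is a series
\begin{equation}
Z(f)=\exp\sum_{\chi\ge-2,\ \chi+n>0}\frac{\hbar^\chi}{n!}\,C_{\chi,n}(f,\dots,f),\qquad f\in E,
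\end{equation}
whose \emph{correlators} $C_{\chi,n}$ are symmetric forms, each depending on finitely many coordinates. A symmetric tensor $V\in E\otimes E$ and a vector $\nu\in E$ act by
\begin{equation}
(V,\nu)\cdot Z=\exp\big(\tfrac{\hbar^2}2\partial_V+\hbar\,\partial_\nu\big)Z .
\end{equation}
This is an action of an additive group. Each new correlator is a finite sum over stable graphs with edges $V$ and leaves $\nu$.

Suppose that $E$ is Lagrangian in a symplectic space. A \emph{polarization} is a Lagrangian complement of $E$. Two polarizations define a \emph{propagator} $V=V(\cP,\cP')$ by
\begin{equation}\label{eqProp}
\cP'=\{\gamma+V(\omega(\cdot,\gamma))\mid\gamma\in\cP\},
\end{equation}
and $V(\cP,\cP'')=V(\cP,\cP')+V(\cP',\cP'')$. This is the formalism of \cite{CI}.

Two partition functions will occur. The first is $Z_Q$, on $\cE$ with the coordinates $X^0,X^1$. Its correlators are the derivatives of $G_\chi$ at $X(q)$. The second is $Z_p$, on power series in $z$. It depends on a series $r(z)=\sum r_jz^j$ with $r_0\neq0$ and on polynomials $\Lambda_g=1+\cdots$ in the Hodge classes. With $T=z(r-r_0)$, its correlators are
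\begin{equation}\label{eqPoint}
C_{2g-2,n}(f_1,\dots,f_n)=\Big(\frac a2\Big)^{1-g}\sum_{m\ge0}\frac{r_0^{2-2g-n-m}}{m!}\int_{\overline M_{g,n+m}}\!\!\Lambda_g\prod_{i\le n}f_i(-\psi_i)\prod_{i>n}T(-\psi_i).
\end{equation}
For dimension reasons, the correlators of $(V,0)\cdot Z_p$ satisfy, for every $V$ and $n\ge2$,
\begin{equation}\label{eqTri}
C_{-2,n+1}(f,\dots,f,z^j)=\begin{cases}0&\text{if }j>n-2,\\ \frac a2\,r_0^{1-n}(-f(0))^n&\text{if }j=n-2.\end{cases}
\end{equation}

\subsection{Topological recursion}\label{subTR}

Consider a germ of spectral curve with coordinate $\zeta$, involution $\zeta\mapsto-\zeta$, one-form $\omega_{0,1}$ and bidifferential $B$. Put $B_0=d\zeta\,d\zeta'/(\zeta-\zeta')^2$. We fix the sign of the recursion by asking that $\omega_{1,1}=-d\zeta/8\zeta^4$ when $\omega_{0,1}=\zeta^2d\zeta$ and $B=B_0$. Define the formal Laplace transform
\begin{equation}
\lap\eta(z)=\frac1{\sqrt{-\pi z}}\int e^{\zeta^2/2z}\,\eta .
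\end{equation}
The theorem of \cite{Ey,DOSS} reads as follows in our normalization. If $zr=\lap{\omega_{0,1}}$, $aV=\lap{B-B_0}$ and $\Lambda_g=1$, then the correlators of $(V,0)\cdot Z_p$ are
\begin{equation}\label{eqDOSS}
C_{2g-2,n}(\lap{d\phi_1},\dots,\lap{d\phi_n})=a^{1-g}\Res_{\zeta_1=0}\cdots\Res_{\zeta_n=0}\ \phi_1(\zeta_1)\cdots\phi_n(\zeta_n)\,\omega_{g,n}.
\end{equation}

\section{Construction of the conifold potentials}\label{secFrames}

\subsection{Change of frame}

Potentials pass from one choice of periods to another as wave functions do. For solutions of the anomaly equation, this is the passage from one holomorphic limit to another \cite{ABK,NW}.

\begin{definition}[Frame]
A \emph{frame} consists of two periods $\tilde X=(\tilde X^0,\tilde X^1)$ whose common kernel $\tilde\cW\subset\cM$ is Lagrangian, and of a vector $c\in\C^2$. After adding a constant quadratic form to $G_{-2}$, we can write $\tilde X=U(X+\Sigma P)$ with $U$ invertible and $\Sigma$ symmetric. The potentials in this frame are defined by
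\begin{equation}
\exp\sum_\chi\hbar^\chi\tilde G_\chi(U\xi-\hbar c)=\exp\Big(-\frac{\hbar^2}2\sum\Sigma^{ij}\partial_i\partial_j\Big)\exp\sum_\chi\hbar^\chi G_\chi(\xi).
\end{equation}
The right-hand side is a Gaussian convolution, evaluated by formal stationary phase.
\end{definition}

The new potentials are defined where $\tilde\cW$ is transverse to $\cE$. They have the form (\ref{eqHom}), for functions $\tilde\cG_\chi$ of $\tilde X^1/\tilde X^0$. The function $\tilde G_{-2}$ generates the same Lagrangian cone as $G_{-2}$, in Darboux coordinates $(\tilde X,\tilde P)$. Hence (\ref{eqYuk}) holds in every frame. As a function of $q$, the disk potential changes by a period: $\tilde G_{-1}=G_{-1}+c\cdot\tilde P$.

Let $\tilde Z_Q$ be the partition function on $\cE$ given by the derivatives of the $\tilde G_\chi$. Let $\cW$ be the common kernel of $\varpi_0$ and $\varpi_1$.

\begin{lemma}\label{lemFrame}
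We have $\tilde Z_Q=(V,\nu)\cdot Z_Q$, with $V=V(\cW,\tilde\cW)$ and $\nu=V(dG_{-1})+c$.
\end{lemma}

\begin{proof}
Expand the integrand around the critical point $X(q)$. The quadratic term of $G_{-2}$ changes the covariance from $-\Sigma$ to $V=-(1+\Sigma\tau)^{-1}\Sigma$. The linear term of $G_{-1}$ shifts the mean by $\hbar V(dG_{-1})$. What remains is $Z_Q$. Finally, (\ref{eqProp}) sends $(X,P)=(0,p)\in\cW$ to $(Vp,p+\tau Vp)$, on which $X+\Sigma P$ vanishes. Thus $V=V(\cW,\tilde\cW)$.
\end{proof}

The next lemma recovers a leaf from the correlators with $\chi=-1$. It will spare us any computation of disk invariants.

\begin{lemma}\label{lemLeaf}
In any frame, let $\nu\in\cE$ have coordinates $\nu^0,\nu^1$, and put $\Delta=\cG_{-1}''/\cG_{-2}'''$. For fixed $q$, the correlators $C_{-1,n}$ of $(0,\nu)\cdot Z_Q$ are the derivatives of a function $X^0\mathcal K(X^1/X^0)$. The value and the first two derivatives of $\mathcal K''/\cG_{-2}'''$ at $t(q)$ are
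\begin{equation}\label{eqThree}
\Delta+\nu^1-t\nu^0,\qquad\Delta'-\nu^0,\qquad\Delta''.
\end{equation}
\end{lemma}

\begin{proof}
The function is $G_{-1}+\sum\nu^i(q)\partial_iG_{-2}$. Hence $\mathcal K=\cG_{-1}+\nu^1\cG_{-2}'+\nu^0(2\cG_{-2}-t\cG_{-2}')$ and $\mathcal K''=\cG_{-1}''+(\nu^1-t\nu^0)\cG_{-2}'''$.
\end{proof}

\subsection{The conifold frame}

\begin{definition}[Conifold frame]
Let $X_c^0=1+O(\delta)$ be a holomorphic period. A frame with periods $(X^0_c,X^1_c)$ is a \emph{conifold frame} if its disk potential is holomorphic. Its potentials are written $\cG^c_\chi$, and its flat coordinate is $t_c=X^1_c/X^0_c=\sqrt a\,\delta+O(\delta^2)$.
\end{definition}

Up to the scale of $t_c$, the periods chosen in \cite[\S2.2]{Esp} are of this kind. By (\ref{eqYuk}),
\begin{equation}\label{eqGenusZero}
\cG^c_{-2}=\tfrac14t_c^2\log t_c+\text{holomorphic}.
\end{equation}

\begin{theorem}\label{thmMain}
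Let $Q$ be a Real quintic or bicubic threefold, oriented as in Subsection \ref{subReal}, and choose either sign of $q^{1/2}$.
\begin{enumerate}[label=(\arabic*)]
\item Every $\cG_\chi(t(q))$ is analytic on $I$.
\item A conifold frame exists for every choice of $X^0_c$.
\item In every conifold frame, $\cG^c_0+\frac5{48}\log t_c$ is holomorphic. For $\chi\ge1$, so is
\begin{equation}
\cG^c_\chi+\frac{(\chi-1)!}{t_c^{\chi}}\,[s^\chi]\,\frac1{4\sinh(s/2)\sinh(s)}.
\end{equation}
\end{enumerate}
\end{theorem}

The first non-zero coefficients in (\ref{eqIntro}) are $c_2=-53/3840$ and $c_4=599/64512$.

\section{A Real master space}\label{secMaster}

\subsection{Definition and signs}\label{subY}

Let $Y\subset\PP^{k+5}\times\C^{2k}$, with coordinates $[\mathbf x:v_+:v_-]$ and $b_j^\pm$, be defined by
\begin{equation}
F_j(\mathbf x)+b_j^+v_+^{a_j}+b_j^-v_-^{a_j}=0,\qquad j=1,\dots,k.
\end{equation}
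It is smooth: differentiate in $b$ where $(v_+,v_-)\ne0$, and in $\mathbf x$ elsewhere. Its involution conjugates the coordinates and exchanges the labels $\pm$. The circle acts with weight $\pm1$ on $v_\pm$ and $\mp a_j$ on $b_j^\pm$, and commutes with the involution. The fixed locus is
\begin{equation}
F=Q\sqcup\{p_+,p_-\},
\end{equation}
and the points $p_\pm$ are conjugate. We set the equivariant parameter $\lambda$ to $1$, and label the points so that $H|_{p_\pm}=\pm1$.

Let $N=\cO(1)\oplus\cO^{k}$ be the bundle of the directions $v_+,b_j^-$, and $\bar N$ its image by the involution. Stably $TY=\Xi\oplus N\oplus\bar N$. The Real sections of $f^*(N\oplus\bar N)$ are the sections of $f^*N$, so the index of this summand is complex. We orient the spaces of Real maps to $Y$ by the construction of \cite{GZ1} on $\Xi$ and by the complex orientation on this index.

The rules (a), (b), (c) concern the determinant lines of a trivialized Real bundle of rank $3$, so they apply to $\Xi$. The summand $N\oplus\bar N$ adds no sign to (a). It adds $(-1)^{k+1}$ to (b), and $(-1)^{d+(k+1)(h-1)}$ to (c) for components of degree $d$. Indeed, a fiber of $N$ is conjugated in the first case, and the index of $N$ on one component in the second.

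Let $A=\C[H]/H^4(1-H^2)$ be the ambient equivariant cohomology of $Y$. We speak of even and odd elements of $A((z))$ with respect to $(H,z)\mapsto(-H,-z)$. Let $\cH=\cH_+\oplus\cH_-$ be the odd part of $A[[z]]\oplus z^{-1}A[z^{-1}]$. By (c), even insertions give zero in Real invariants.

\begin{definition}
The partition function $Z_Y$ on $\cH_+$ has the correlators
\begin{equation}
C^Y_{\chi,n}(f_1,\dots,f_n)=\frac{1}{2^{n}a^{\chi}}\sum_dq^{d/2}\int\prod_{i=1}^n\mathrm{ev}_i^*f_i(-\bar\psi_i).
\end{equation}
The integral is defined by localization. It is taken over the Real maps of degree $d$ with $n$ ordered pairs of conjugate points, whose domain is connected of genus $\chi+1$ or a doublet of a curve of genus $\chi/2+1$. The $\bar\psi_i$ are the ancestor classes.
\end{definition}

The normal bundle of the locus of maps to $Q$ is the index of $N$. Its inverse Euler class has constant term $a^\chi$, which the normalization cancels.

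We normalize the Complex invariants of $Y$ accordingly. In genus $h$ and degree $d$ we multiply them by $(-1)^d((-1)^ka^{-2})^{h-1}$, so that the doublet part of $C^Y_{\chi,n}$ is half the Complex correlator. The pairing becomes
\begin{equation}\label{eqPairing}
(\alpha,\beta)=-a\sum\Res\frac{\alpha\beta\,dH}{H^4(1-H^2)} .
\end{equation}
The factor attached to a pair of conjugate nodes is $(-1)^ka^{-2}$ as well. Therefore \emph{Real classes split along conjugate nodes by the inverse of (\ref{eqPairing}), with no further sign}.

\begin{lemma}\label{lemPoly}
On monomials in $H$ and $z$, the correlators $C^Y_{\chi,n}$ are polynomials in $q^{1/2}$.
\end{lemma}

\begin{proof}
A connected curve lies in a fiber of $Y\to\C^{2k}$. The moduli space thus maps properly and equivariantly to the real locus of $\C^{2k}$, or to $\C^{2k}$ for doublets with a chosen component. Multiplying by the equivariant Thom class of this representation makes the support of the integrand compact. Hence $\lambda^{2k}$ times the integral is a polynomial in $\lambda$. Since $c_1(Y)=2H$, it is homogeneous of degree $\mathrm{const}-d$. It vanishes for large $d$.
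\end{proof}

\subsection{Genus zero}\label{subGenusZero}

Put $\langle f,g\rangle=(f(-z),g(z))$, and give $\cH$ the symplectic form $\omega=\frac12\Res_{z=0}\langle\,,\rangle dz$. Let $e_i,e^i$ be dual bases of $A$. If $M\in\mathrm{End}(A)[[z]]$ preserves $\langle\,,\rangle$ and the parity, then $V(\cH_-,M\cH_-)$ is twice the odd$\,\otimes\,$odd part of Givental's edge term
\begin{equation}\label{eqEdge}
\frac{\sum_iM(z)e_i\otimes M(z')e^i-\sum_ie_i\otimes e^i}{z+z'}.
\end{equation}
The factor $2$ comes from the $\frac12$ in $\omega$.

Let $S$ be the fundamental solution of the small quantum connection of $Y$. It preserves $\langle\,,\rangle$, and $zD(Sf)=S(zDf+H\star f)$. The variety $Y$ is cut out by a convex bundle and has index $2$. By \cite{Giv96}, $S(1)$ is obtained from the sum in (\ref{eqIQ}), read in $A$, by dividing its $d$-th term by $\prod_{i=1}^d(1-(H+iz)^2)$. It is annihilated by
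\begin{equation}
\cD-z^2D^6.
\end{equation}
We identify $f\in A((z))$ with the differential operator of order at most $5$ such that $Sf=f\cdot S(1)$. For degree reasons, $(zD)^i$ corresponds to $H^i$ plus lower powers of $H$ with coefficients polynomial in $q$ and $z$. It has the parity of $i$, and $zD$ corresponds to $H$.

Consider the theory of $F$ twisted by the inverse Euler class of its normal bundle. By localization in genus $0$ \cite{Giv01,CGT}, the expansion of $S$ at $z=0$ factors as
\begin{equation}\label{eqFactor}
S=S_F\,M,\qquad M\in\mathrm{End}(A)[[z]],
\end{equation}
where $S_F$ is the fundamental solution of this twisted theory at some point $\mathbf t$. Since $S(1)$ is even, $\mathbf t$ is odd and $M$ preserves the parity.

At $p_+$, (\ref{eqFactor}) gives $\Psi:=S(1)|_{p_+}=e^{\mathbf t_+/z}r(z)$ for a power series $r$. Substituting in the differential equation gives $D\mathbf t_+=L$, where $L=\sqrt\delta$, and
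\begin{equation}\label{eqTransport}
\sum_{i=1}^6z^i\,\mathcal T_i\,r=0,\qquad\mathcal T_1=L^3(1-L^2)\big(L\partial_L+\tfrac52\big).
\end{equation}
Here $\mathcal T_i$ is $L^{6-3i}$ times a polynomial in $L$ and $L\partial_L$. Thus $r_0=L^{-5/2}$, and by induction every $r_j$ is analytic on $I$. From now on $Z_p$ is defined with this $r$, and with the Hodge classes $\Lambda_g$ of the localization formula at $p_+$.

At $Q$, let $s_m$ be the polynomial with $s_m(d)=1^{2m}+\dots+d^{2m}$, and put
\begin{equation}
\Gamma(y)=\exp\sum_{m\ge1}\frac{z^{2m}}m\,s_m(y).
\end{equation}
Then $\Gamma(H/z)\,S(1)|_Q=\Gamma(D)I_Q$ and $\Gamma(H/z)\Gamma(-H/z)=(1-H^2)^{-1}$. We abbreviate $\Gamma(D)$ to $\Gamma$. It is a series in $z^2$ of differential operators with constant coefficients, so it preserves holomorphy.

Grade $\C[H]/H^4((z))$ by $\deg H=\deg z=1$, and give it the pairing $-\int_Q$. Its part of degree $1$ is the symplectic space $\cM$, the basis $z(H/z)^j$ being dual to $(\varpi_j)$. Let $\cN_+$ and $\cN_-$ be the parts of odd degree $\ge3$ and $\le-1$. Let $\cH^p=\cH^p_+\oplus\cH^p_-$ be the space of Laurent series in $z$.

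\begin{lemma}\label{lemSplit}
The map $f\mapsto(f\cdot\Gamma I_Q,\ e^{-\mathbf t_+/z}f\cdot\Psi)$ gives decompositions
\begin{equation}
\cH=\cM\oplus(\cN_+\oplus\cN_-)\oplus\cH^p,\qquad\cH_+=\cE\oplus\cN_+\oplus\cH^p_+,
\end{equation}
which are analytic on $I$. The three summands of the first are orthogonal. For a period $\varpi$, define $\gamma_\varpi\in\cM\subset\cH$ by $\omega(\gamma_\varpi,m)=m(\varpi)$ for $m\in\cM$. Then
\begin{equation}\label{eqGamma}
\langle\gamma_\varpi,f\rangle=2z^{-2}\,f\cdot\Gamma\varpi\qquad\text{for all }f\in A((z)).
\end{equation}
In particular, if $\varpi$ is holomorphic, then $\gamma_\varpi$ has holomorphic coefficients.
\end{lemma}

\begin{proof}
An odd element is determined at $p_-$ by its value at $p_+$. The map is $M$ followed, on the factor $Q$, by $\Gamma(H/z)S_F$. It is an isometry, because $\Gamma(H/z)$ turns the twisted pairing into $-\int_Q$.

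Since $Q$ is Calabi--Yau and $\mathbf t$ is odd, $\Gamma(H/z)S_F$ does not lower the degree. Its part of degree $0$ is the untwisted fundamental solution of $Q$. Taking the lowest degree in $S(1)=S_FM(1)$, we find that $\mathbf t|_Q=tH+\cdots$ and $M(1)|_Q=\varpi_0+\cdots$. Hence the part of degree $0$ acts by
\begin{equation}\label{eqDegOne}
z\mapsto\Omega/\varpi_0,\qquad H\mapsto\partial_t(\Omega/\varpi_0),\qquad\mathrm{span}(H^2/z,H^3/z^2)\to\cW.
\end{equation}
All elements of degree $\ge3$ are power series in $z$, and the decomposition of $\cH_+$ follows. The map has analytic coefficients, and so has its inverse, which is its adjoint. Finally, $\langle\gamma,m\rangle=2\omega(\gamma,m)/z$ on $\cM$ for degree reasons. This gives (\ref{eqGamma}).
\end{proof}

We write $\pi_Q$ and $\pi_p$ for the projections to $\cM$ and $\cH^p$. The \emph{reduction} of a polarization $\cP$ of $\cH$ is the image of $\cP\cap\cN_+^\perp$ in $\cM\oplus\cH^p$. It is a polarization there. By (\ref{eqProp}), the projection of $V(\cP,\cP')$ is the propagator between the reductions. Only this projection acts on a partition function which is constant along $\cN_+$. By (\ref{eqDegOne}), $M^{-1}\cH_-$ has the same reduction as
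\begin{equation}
\cP_0=\cW\oplus\cN_-\oplus\cH^p_-.
\end{equation}

\subsection{Localization formula}

We view $Z_QZ_p$ as a partition function on $\cH_+$, constant along $\cN_+$.

\begin{proposition}\label{propLoc}
There is a formal series $\nu\in\cH_+$ such that
\begin{equation}
Z_Y=\big(V(\cP_0,\cH_-),\nu\big)\cdot(Z_QZ_p).
\end{equation}
\end{proposition}

\begin{proof}
We follow Givental's argument \cite{Giv01}, in the form given in \cite[\S3]{CGT} for fixed loci of positive dimension, and record what the involution changes.

\emph{Fixed maps.} Consider a fixed Real map contributing to $C^Y_{\chi,n}$. Call a component \emph{moving} if it is not mapped to $F$. A moving component is rational with at most two special points, so the stabilization of the domain contracts it. Call \emph{core} a maximal connected subcurve mapped to $F$ which the stabilization does not contract entirely. A core is either a connected Real curve in $Q$, or half of a doublet in $Q$ or over $p_\pm$. The rest of the domain consists of rational trees of three kinds. A \emph{tail} meets the cores at one node. A \emph{leg} meets them at one node and carries one marked point. A \emph{bridge} meets them at two nodes.

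Each of these nodes joins a core to a moving component, so its smoothing has non-zero weight. The involution cannot exchange its two branches. Nor can it preserve them, because it reverses the weights of tangent lines. Hence these nodes come in conjugate pairs, and so do tails and legs. A bridge is either one of a conjugate pair, or invariant with its two ends exchanged.

We cut at these nodes only. The trees may vary in families, and we do not need to describe them. A tree leaves $Q$ along a line to $p_+$ or $p_-$. All moving components through such a point have weights of the same sign there, so this line cannot be smoothed with the rest of the tree inside the fixed locus. The classes which trees insert on $Q$ are therefore polynomials in $H$.

\emph{Weights.} Let $\epsilon(z)$, $\ell(f)(z)$ and $E(z,z')$ be the total contributions of tails, legs and bridges in the Complex theory. Here $-z$ stands for the cotangent class on the core, and the empty leg is allowed. By Subsection \ref{subY}, a conjugate pair of trees contributes exactly as one of its members does in the Complex theory. A pair of tails has two members, and a pair of bridges has four oriented members. They thus insert $\epsilon/2$ and $E/4$ at ordered pairs of points. With the normalization $2^{-n}$, tails insert $\epsilon$ and pairs of bridges act by $\exp(\hbar^2\partial_E)$. An invariant bridge occupies one pair of points and increases $\chi$ by one. Such bridges act by $\exp(\hbar\partial_{\nu_0})$, for some series $\nu_0$.

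\emph{Resummation.} The ancestor--descendant relation removes the insertions $\epsilon$ from a core. It replaces every other insertion $g$ by the ancestor insertion $[S_F^{-1}g]_+$ at the point $\mathbf t$, and adds any number of insertions $M(z)-z$, where $M(z)$ is the image of the vector $z$. Its proof uses only the splitting along the divisors where a rational tail carries a marked point. For Real cores such tails come in conjugate pairs and split by the same rule. The relation therefore holds for them, with the same $S_F$.

The series $\epsilon,\ell,E$ are those of the Complex theory. So, as in \cite{Giv01,CGT}, the localization of the genus $0$ two-point functions shows that $\ell(f)$ becomes $Mf$ and $E$ becomes (\ref{eqEdge}). Cores only see odd insertions. Hence $\exp(\hbar^2\partial_E)$ becomes the action of $V(\cH_-,M\cH_-)$, which $M^{-1}$ carries to $V(M^{-1}\cH_-,\cH_-)$.

\emph{Cores.} The doublets over $p_\pm$ give half the sum of two equal Complex contributions. The fundamental class of $p_+$ has square $a/2$ for (\ref{eqPairing}), so the result is (\ref{eqPoint}).

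Real maps to $Q$ with $n$ pairs of points have real virtual dimension $2n$. Every insertion is odd, hence of degree at least $1$. So only the parts of degree $1$ contribute, along with the constant term of the twisting class. We are left with insertions of $H$ and of $z=-\bar\psi$, and with any number of insertions $(\varpi_0-1)z$. By the dilaton and divisor equations, these correlators are the derivatives of $G_\chi$ at $\varpi_0(1,t)$ in the directions $(0,1)$ and $(1,t)$. In view of (\ref{eqDegOne}), this is $Z_Q$.

Finally, we may replace $M^{-1}\cH_-$ by $\cP_0$, which has the same reduction.
\end{proof}

\subsection{Analytic continuation}

\begin{proof}[Proof of Theorem \ref{thmMain}(1)]
By Lemmas \ref{lemPoly} and \ref{lemSplit} and Proposition \ref{propLoc}, the correlators of
\begin{equation}
\big(V(\cH_-,\cP_0),0\big)\cdot Z_Y=(0,\nu)\cdot(Z_QZ_p)
\end{equation}
are analytic on $I$. So are the correlators with $n\geq1$ of the factor $(0,\pi_p\nu)\cdot Z_p$. Taking $\chi=-1$ and using (\ref{eqTri}), we see that $\pi_p\nu$ is analytic. Hence this whole factor is analytic, and so is the other factor $(0,\pi_Q\nu)\cdot Z_Q$.

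The function $\cG_{-2}'''$ does not vanish on $I$, so the three functions (\ref{eqThree}) are analytic. Integrating the third shows that $\Delta$ and $\cG_{-1}$ are analytic. The first two then show that $\pi_Q\nu$ is analytic. We can therefore undo the translation, and all the correlators of $Z_Q$ are analytic.
\end{proof}

\section{The gap}\label{secGap}

We now work on a small interval $0<\delta<\delta_0$. Let $\mathcal R$ be the ring of holomorphic germs. An element of $A((z))$ is \emph{regular} if its coefficients lie in $\mathcal R$. Fix a frame with periods $(X^0_c,X^1_c)$, with $c$ arbitrary for the moment. Let $\cW^c$ be its Lagrangian plane, which is spanned by $\gamma_{X_c^0}$ and $\gamma_{X_c^1}$. Let $Z^c_Q$ be its partition function.

\subsection{A regular polarization}

The Wronskian of $X^0_c$ and $X^1_c$ is a unit of $\mathcal R$. Hence there is a unique operator
\begin{equation}
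\alpha_0=z^2(D^2+\kappa_1D+\kappa_0),\qquad\kappa_i\in\mathcal R[[z^2]],
\end{equation}
which annihilates $\Gamma X^0_c$ and $\Gamma X^1_c$. The pairing $(H^i,H^j)$ vanishes if $i+j<5$ or $i+j$ is even, and equals $a$ if $i+j=5$. So $\langle\alpha_0,zD\alpha_0\rangle\in a+z^2\mathcal R[[z^2]]$. Let $\alpha_1$ be the multiple of $zD\alpha_0$ with $\langle\alpha_0,\alpha_1\rangle=a$, and put $\rho_i=e^{-\mathbf t_+/z}\alpha_i\cdot\Psi$.

\begin{lemma}\label{lemPol}
There is a polarization $\cP$ of $\cH$ such that $V(\cH_-,\cP)$ is regular and the reduction of $\cP$ has the form $\cW^c\oplus\cP^p$. The propagator $V_p=V(\cH^p_-,\cP^p)$ is given by
\begin{equation}\label{eqVp}
aV_p=\frac{\rho_0(z)\rho_1(z')+\rho_1(z)\rho_0(z')-2}{z+z'}+\frac{\rho_0(z)\rho_1(z')-\rho_1(z)\rho_0(z')}{z-z'}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta_0=z^2\gamma_{X_c^0}$ and $\beta_1=z(\gamma_{X_c^1}-t_c\gamma_{X_c^0})$. By (\ref{eqGamma}), they belong to $A\otimes\mathcal R[[z]]$ and are orthogonal to $\alpha_0,\alpha_1$. Modulo $z$, the matrix of their pairings with $1$ and $zD$ is $\mathrm{diag}(2X^0_c,-2X^0_cDt_c)$, which is invertible. Since $\cW^c$ is Lagrangian, $\langle\beta_i,\beta_j\rangle=0$. Moreover $\langle f,f\rangle=0$ whenever $f$ is even or odd, because this series is then both even and odd in $z$.

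It follows that $\beta_0,\beta_1,\alpha_0,\alpha_1,1,zD$ is a basis of $A\otimes\mathcal R[[z]]$. By the Gram--Schmidt process we replace $1,zD$ by elements $\beta^0,\beta^1$ of definite parity, such that $(\beta_0,\beta^0)$, $(\beta_1,\beta^1)$ and $(\alpha_0,\alpha_1/a)$ are mutually orthogonal hyperbolic pairs. Let $\cP$ be the odd part of the span of this basis over $z^{-1}\mathcal R[z^{-1}]$. It is a polarization, and $V(\cH_-,\cP)$ is regular.

The polarization $\cP$ contains $\cW^c$. Its reduction is then contained in the orthogonal $\cW^c\oplus\cH^p$ of $\cW^c$, and has the required form.

The tensor $V_p$ is given by the components at $p_\pm$ of (\ref{eqEdge}), written in the new basis. The $\beta_i$ have no such components, so only the pair $(\alpha_0,\alpha_1)$ contributes. The components of $\alpha_0,\alpha_1$ at $p_-$ are $\rho_0(-z),-\rho_1(-z)$. If $V_{++}$ and $V_{+-}$ denote the components of (\ref{eqEdge}), twice the odd part is $V_{++}(z,z')-V_{+-}(z,-z')$. This is (\ref{eqVp}).
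\end{proof}

Put $Z^c_Y=(V(\cH_-,\cP),0)\cdot Z_Y$ and $Z_p^c=(V_p,0)\cdot Z_p$. Proposition \ref{propLoc} and Lemmas \ref{lemFrame} and \ref{lemPol} give the factorization
\begin{equation}\label{eqFact}
Z^c_Y(f)=Z^c_Q(\pi_Qf+\hbar\nu_Q)\;Z^c_p(\pi_pf+\hbar\nu_p)
\end{equation}
for some $\nu_Q\in\cE$ and $\nu_p\in\cH^p_+$. By Lemma \ref{lemPoly}, \emph{the correlators of $Z_Y^c$ are holomorphic on regular insertions}.

\subsection{Vanishing of the subleading poles}

\begin{proposition}\label{propGap}
The coordinates of $\nu_Q$ are holomorphic. There are constants $c_\chi$ such that $\cG^c_0-c_0\log t_c$ and $\cG_\chi^c-c_\chi t_c^{-\chi}$, for $\chi\ge1$, are holomorphic. Moreover, $c$ can be chosen so that $\cG^c_{-1}$ is holomorphic.
\end{proposition}

\begin{proof}
In this proof all periods and potentials refer to the chosen frame, and we drop the index $c$. By (\ref{eqGenusZero}), the logarithm cancels in
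\begin{equation}
P_0=\partial_0G_{-2}=X^0(2\cG_{-2}-t\cG_{-2}').
\end{equation}
So the period $P_0$ and the derivatives $\tau_{0i}=\partial_iP_0$ are holomorphic. By Lemma \ref{lemSplit}, the vector
\begin{equation}
e=\gamma_{P_0}-\tau_{00}\gamma_{X^0}-\tau_{01}\gamma_{X^1}
\end{equation}
is regular. It is the element $\partial/\partial X^0$ of $\cE$. In particular $e\in\cH_+$ and $\pi_pe=0$.

The regular vectors $z$ and $H$ project to $\Omega$ and $D\Omega$, whose coordinates form an invertible matrix over $\mathcal R$. Differentiate the logarithm of (\ref{eqFact}) along $e$ and along these two vectors. The second factor drops out. We conclude that, in the coordinates $X^0,X^1$, \emph{every correlator of $(0,\nu_Q)\cdot Z^c_Q$ with at least one insertion $\partial_0$ is holomorphic}.

Take first $\chi=-1$, with the notation of Lemma \ref{lemLeaf}. We have $\partial_0\partial_1(X^0\mathcal K)=-t\mathcal K''/X^0$. So the derivatives of $t\mathcal K''$ at $t(q)$ are holomorphic functions of $q$. Since $t\cG_{-2}'''$ is a unit, the three functions (\ref{eqThree}) are holomorphic. Hence $\Delta$ is holomorphic, and then so is $\nu_Q$. Changing $c$ adds an arbitrary affine function of $t$ to $\Delta$. The function $\cG_{-1}''=\Delta\,\cG_{-2}'''$ is holomorphic as soon as $\Delta$ vanishes at $t=0$. This proves the last claim.

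Since $\nu_Q$ is holomorphic, we can undo the translation. Thus $\partial_0G_\chi$ is holomorphic for every $\chi\ge0$. By (\ref{eqHom}), this means that
\begin{equation}
t\,\cG_\chi'+\chi\,\cG_\chi\in\mathcal R.
\end{equation}
This differential equation has a holomorphic solution. The solutions of the homogeneous equation are the multiples of $t^{-\chi}$ when $\chi\geq1$. For $\chi=0$ we integrate directly, and get a multiple of $\log t$ plus a holomorphic function.
\end{proof}

This proves Theorem \ref{thmMain}(2), and (3) except for the values of the $c_\chi$.

\section{The leading coefficient}\label{secLeading}

We now assume that the frame is a conifold frame. The vector $\nu_Q$ is the projection of a regular combination of $z$ and $H$. After translating $Z_Y^c$ by this combination, we may assume that $\nu_Q=0$ in (\ref{eqFact}). Let $C^p_{\chi,n}$ be the correlator of $(0,\nu_p)\cdot Z^c_p$ with $n$ insertions $\pi_pH$. Then
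\begin{equation}\label{eqCancel}
D\big(G^c_\chi(X_c(q))\big)+C^p_{\chi,1}\in\mathcal R\quad(\chi\ge0),\qquad C^p_{-1,n}\in\mathcal R\quad(n\ge2).
\end{equation}

\subsection{Scaling limit}

Let $\omega_{g,n}$ be the differentials of topological recursion on the $y$-line, for the data
\begin{equation}\label{eqCurve}
x=\tfrac12\log y+\log(1-y),\qquad\omega_{0,1}=y\,dx,\qquad B=\frac{dy\,dy'}{(y-y')^2}.
\end{equation}
The only zero of $dx$ is $y=1/3$.

\begin{lemma}\label{lemScaling}
As $\delta\to0$, the function $\delta^{\chi+1}C^p_{\chi,1}$ tends to $0$ if $\chi$ is odd. If $\chi=2g-2$, it tends to
\begin{equation}
\tfrac12\,a^{1-g}\Res_{y=1/3}\,\log y\ \omega_{g,1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi(w)=w^3/3-w$. We take Laplace transforms at $w=1$, with $\zeta^2/2=\xi(w)-\xi(1)$, so that $\lap{dw}=1+O(z)$.

\emph{The series.} By induction on (\ref{eqTransport}), $L^{5/2+3j}r_j\in\C+L\,\C\{L\}[\log L]$. For $j\geq1$, the constant of integration does not affect the constant term. These constant terms therefore depend only on the leading part of $\cD-z^2D^6$, for the weights $2$ of $\delta$ and $3$ of $z$. This leading part is $\partial_\delta^2(\delta-z^2\partial_\delta^2)\partial_\delta^2$. It annihilates $\int e^{(w^3/3-\delta w)/z}w^{-2}dw$, on which $-z\partial_\delta$ inserts a factor $w$. Coefficient by coefficient, we obtain
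\begin{equation}\label{eqLimits}
\begin{aligned}
L^{5/2}r(L^3z)&\to\lap{dw/w^2},& L^{3/2}(\pi_pH)(L^3z)&\to\lap{dw/w},\\
L^{1/2}\rho_0(L^3z)&\to\lap{dw},& L^{-1/2}\rho_1(L^3z)&\to\lap{w\,dw}.
\end{aligned}
\end{equation}
By (\ref{eqVp}), $L^3V_p(L^3z,L^3z')$ also has a limit $V^0$.

\emph{The graphs.} Count dimensions in (\ref{eqPoint}). When $r$ is rescaled as in (\ref{eqLimits}) and the insertions are evaluated at $L^3z$, a vertex of type $(g,n)$ produces a factor $\delta^{2-2g}L^{-n/2}$. A Hodge class of degree $i$ produces a further factor $L^{3i}$. Hence $\delta^{\chi+n}C^p_{\chi,n}$ is the same graph sum, formed with the rescaled $r$, $\pi_pH$ and $V_p$, with the leaf $L^{3/2}\nu_p(L^3z)$, and with classes $\Lambda_g$ which tend to $1$.

By (\ref{eqCancel}), $\delta^{n-1}C^p_{-1,n}\to0$ for all $n\ge2$. By (\ref{eqTri}), the coefficients of the rescaled leaf then tend to $0$, one after the other. A graph with odd $\chi$ has at least one leaf, which proves the first claim.

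\emph{The curve.} Put $B_1=dw\,dw'/(w-w')^2$ and $\eta_i=d\big(w^i/(w^2-1)\big)$. Following \cite{Ey}, we use the identity
\begin{equation}
\Big(d\frac1{d\xi(w)}+d'\frac1{d\xi(w')}\Big)B_1=-\eta_0(w)\eta_1(w')-\eta_1(w)\eta_0(w').
\end{equation}
The same operator sends $B_0$ to $-d(1/\zeta)\,d(1/\zeta')$. Integration by parts gives $\lap{d(\eta/d\xi)}=-\lap\eta/z$. So the first term of (\ref{eqVp}) tends to $\lap{B_1-B_0}$. The same identity at $(w,-w')$ shows that the second term tends to $\lap{B_1(w,-w')}$. For $y=w^2/3$ we have $B_1(w,w')+B_1(w,-w')=B$. Thus $aV^0=\lap{B-B_0}$.

Next, $z\lap{dw/w^2}=\lap{d\xi/w}$. Since $\xi=w(y-1)$, we have $d\xi/\xi=dx$ and $d\xi/w=y\,dx-dx$. The functions $\xi$ and $x$ define the same local involution, and the invariant form $dx$ does not affect the recursion. It remains to apply (\ref{eqDOSS}) with $\phi=\log w$, which is $\frac12\log y$ up to a constant.
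\end{proof}

\subsection{Closed formula}

Put $\cS(s)=\sinh(s/2)/(s/2)$, and define $b_g$ by $1/(\cS(s)\cS(2s))=\sum_gb_gs^{2g}$.

\begin{lemma}\label{lemResidue}
For $g\ge1$, we have $\Res_{y=1/3}\log y\ \omega_{g,1}=(2g-2)!\,b_g$.
\end{lemma}

\begin{proof}
The only pole of $\omega_{g,1}$ is at $1/3$. Write $\omega_{g,1}=dh$, with $h$ rational and $h(\infty)=0$. By the residue theorem, the residues at $1/3$ of $\log y\ \omega_{g,1}$ and of $\log(1-y)\,\omega_{g,1}$ are $h(0)$ and $h(1)$. The polar part of $\omega_{g,1}$ is anti-invariant under the local involution, so $x\,\omega_{g,1}$ has no residue. Thus $h(1)=-h(0)/2$, and
\begin{equation}\label{eqInt}
\int_0^1\omega_{g,1}=-\tfrac32\,h(0).
\end{equation}

Write $\partial=d/dy$, $x_1=\frac12\log y$ and $x_2=\log(1-y)$. Put $K_1=\cS(2\hbar\partial)^{-1}-1$ and $K_2=\cS(\hbar\partial)^{-1}-1$, and let $\hat x=x+K_1x_1+K_2x_2$. The $x$--$y$ swap formula \cite[Proposition 3.1]{ABDKS}, with our sign of $\omega_{0,1}$, states that
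\begin{equation}
\omega_{g,1}=[\hbar^{2g}]\sum_{j\ge0}\Big(d\frac1{dx}\Big)^j\,[u^{j+1}]\,e^{-u(\cS(u\hbar\partial)\hat x-x)}\,dy .
\end{equation}
Let $R=\partial^{-1}K_1x_1+\partial^{-1}K_2x_2$. Its coefficients are rational functions, and $R'=\hat x-x$. For $\mathrm{Re}\,u\ll0$ we can integrate by parts:
\begin{align}
\int_0^1e^{-ux}\omega_{g,1}&=[\hbar^{2g}]\,\frac1u\int_0^1e^{-ux}\,e^{-u(\cS(u\hbar\partial)\hat x-x)}\,dy\notag\\
&=[\hbar^{2g}]\,u\int_0^1e^{-ux}\big(\tfrac12R'^2-Rx'+O(u)\big)\,dy.
\end{align}
Both sides continue meromorphically in $u$. Let $\varphi$ be a rational function with poles at $0$ and $1$ only. The continuation of $\int_0^1e^{-ux}\varphi\,dy$ has at most a simple pole at $u=0$, with residue $\Res_1\varphi-2\Res_0\varphi$. This equals $-3\Res_0\varphi$ if $\varphi=O(y^{-2})$ at infinity. Letting $u\to0$ and using (\ref{eqInt}), we get
\begin{equation}
h(0)=2\,[\hbar^{2g}]\Res_{y=0}\big(\tfrac12R'^2-Rx'\big)dy.
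\end{equation}
The terms involving only $x_1$ are even in $y$, and those involving only $x_2$ have no pole at $0$. For $\varphi$ without pole at $0$, we have $\Res_0(\varphi\,\partial^{2m}x_1)=-\frac12\partial^{2m-1}\varphi(0)$. The three mixed terms therefore give
\begin{equation}
h(0)=-[\hbar^{2g}]\,\partial^{-1}(K_1K_2+K_1+K_2)x_2\big|_{y=0}=-b_g\,\partial^{2g-1}x_2(0)=(2g-2)!\,b_g.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}(3)]
Recall that $t_c\sim\sqrt a\,\delta$ and $D=-(1-\delta)\partial_\delta$. By Proposition \ref{propGap}, $\delta^{\chi+1}DG^c_\chi$ tends to $\chi\,c_\chi a^{-\chi/2}$ if $\chi\ge1$, and to $-c_0$ if $\chi=0$. We compare with Lemmas \ref{lemScaling} and \ref{lemResidue} through (\ref{eqCancel}). We find $c_\chi=0$ for odd $\chi$, and
\begin{equation}
c_0=\tfrac12b_1=-\tfrac5{48},\qquad c_{2g-2}=-\tfrac12(2g-3)!\,b_g\quad(g\ge2).
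\end{equation}
Since $4\sinh(s/2)\sinh(s)=2s^2\cS(s)\cS(2s)$, these are the stated values.
\end{proof}

\begin{example}
The value of $c_0$ can be checked without topological recursion. The four limits in (\ref{eqLimits}) begin with $1-\frac{101}{48}z$, $1-\frac{41}{48}z$, $1-\frac5{48}z$ and $1+\frac7{48}z$. By (\ref{eqVp}), $aV^0(0,0)=\frac1{24}-\frac14=-\frac5{24}$. Two graphs contribute to $C^p_{0,1}$: a vertex of genus $1$, and a vertex of genus $0$ with a loop. They give
\begin{equation}
c_0=\lim\delta\,C^p_{0,1}=\frac1{24}\Big(\frac{41}{48}-\frac{101}{48}\Big)-\frac14\cdot\frac5{24}=-\frac5{48}.
\end{equation}
\end{example}

\begin{remark}\label{remLocal}
The poles of (\ref{eqLocal}) at $t=0$ are obtained by replacing the sums by integrals, order by order in $\hbar$. Put $s=d\hbar/2$ for the connected covers and $s=d\hbar$ for the doublets. The two families combine through the identity
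\begin{equation}
\pm\frac1{4\sinh(s)}-\frac1{8\sinh^2(s/2)}=-\frac{e^{\mp s/2}}{4\sinh(s/2)\sinh(s)}.
\end{equation}
The exponential is absorbed by the translation of $t$ by $\pm\hbar/2$ which makes the disk potential holomorphic. What remains are the coefficients $c_\chi$. The conifold singularity of the Real quintic is thus, to all orders, the one produced by the signed Real covers of a single sphere.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{ABK} M. Aganagic, V. Bouchard, A. Klemm, \emph{Topological strings and (almost) modular forms}, Comm. Math. Phys. 277 (2008).
\bibitem{ABDKS} A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, \emph{Log topological recursion through the prism of $x-y$ swap}, arXiv:2312.16950.
\bibitem{Bri} A. Brini, \emph{Conifold gap and all-genus mirror symmetry for local $\PP^2$}, preprint (2025).
\bibitem{CGL} H.-L. Chang, S. Guo, J. Li, \emph{Polynomial structure of Gromov--Witten potential of quintic 3-folds}, Ann. of Math. 194 (2021).
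\bibitem{CGYZ} H.-L. Chang, S. Guo, L. You, H. Zhang, \emph{Conifold gap for the quintic threefold}, arXiv:2609.13921.
\bibitem{CCFZ} J. Chen, L. Chen, B. Fang, Z. Zong, \emph{Conifold gap theorem for topological recursion}, arXiv:2608.11960.
\bibitem{CGT} T. Coates, A. Givental, H.-H. Tseng, \emph{Virasoro constraints for toric bundles}, arXiv:1508.06282.
\bibitem{CI} T. Coates, H. Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).
\bibitem{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin, L. Spitz, \emph{Identification of the Givental formula with the spectral curve topological recursion procedure}, Comm. Math. Phys. 328 (2014).
\bibitem{Esp} F. Espreafico, \emph{Gauss--Manin connection in disguise: holomorphic anomaly equations and higher genus real Gromov--Witten invariants}, arXiv:2610.14189.
\bibitem{Ey} B. Eynard, \emph{Invariants of spectral curves and intersection theory of moduli spaces of complex curves}, Commun. Number Theory Phys. 8 (2014).
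\bibitem{GI} P. Georgieva, E.-N. Ionel, \emph{A Klein TQFT: the local Real Gromov--Witten theory of curves}, arXiv:1812.02505.
\bibitem{GZ1} P. Georgieva, A. Zinger, \emph{Real Gromov--Witten theory in all genera and real enumerative geometry: construction}, Ann. of Math. 188 (2018).
\bibitem{GZ2} P. Georgieva, A. Zinger, \emph{Real Gromov--Witten theory in all genera and real enumerative geometry: properties}, arXiv:1507.06633.
\bibitem{GZ3} P. Georgieva, A. Zinger, \emph{Real Gromov--Witten theory in all genera and real enumerative geometry: computation}, arXiv:1510.07568.
\bibitem{GZ4} P. Georgieva, A. Zinger, \emph{Geometric properties of real Gromov--Witten invariants}, arXiv:2311.11994.
\bibitem{GZ5} P. Georgieva, A. Zinger, \emph{Algebraic properties of real Gromov--Witten invariants}, arXiv:2311.11999.
\bibitem{Giv96} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).
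\bibitem{Giv01} A. Givental, \emph{Semisimple Frobenius structures at higher genus}, Int. Math. Res. Not. (2001).
\bibitem{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem{Gue} J. Gu\'er\'e, \emph{Hodge--Gromov--Witten theory}, arXiv:1908.11409.
\bibitem{Gui} T. Guidoni, \emph{Signed Real Hurwitz numbers}, arXiv:2311.16032.
\bibitem{HKQ} M.-x. Huang, A. Klemm, S. Quackenbush, \emph{Topological string theory on compact Calabi--Yau: modularity and boundary conditions}, Lecture Notes in Phys. 757 (2009).
\bibitem{KW} D. Krefl, J. Walcher, \emph{The real topological string on a local Calabi--Yau}, arXiv:0902.0616.
\bibitem{KW2} D. Krefl, J. Walcher, \emph{Extended holomorphic anomaly in gauge theory}, Lett. Math. Phys. 95 (2011).
\bibitem{NW} A. Neitzke, J. Walcher, \emph{Background independence and the open topological string wavefunction}, arXiv:0709.2390.
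\bibitem{PSW} R. Pandharipande, J. Solomon, J. Walcher, \emph{Disk enumeration on the quintic 3-fold}, J. Amer. Math. Soc. 21 (2008).
\bibitem{PZ} A. Popa, A. Zinger, \emph{Mirror symmetry for closed, open, and unoriented Gromov--Witten invariants}, arXiv:1010.1946.
\bibitem{Wal} J. Walcher, \emph{Evidence for tadpole cancellation in the topological string}, Commun. Number Theory Phys. 3 (2009).
\bibitem{XY} \emph{The conifold gap from the $x$-$y$ swap: local recursion, the formal quintic, and toric mirrors}, arXiv:2612.09808.
\end{thebibliography}

\end{document}
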